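\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}

\title{An Ole\u{\i}nik type estimate for scalar conservation laws\\ in several space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jabin conjectured that the divergence of the characteristic speed $f'(u)$ of a bounded entropy solution of a nondegenerate scalar conservation law is a measure. We prove that, after integration in time, this is true up to an arbitrarily small loss of derivatives: $\dv_x f'(u)$ belongs to $L^1_{loc}((0,\infty);W^{-s,1}_{loc})$ for every $s>0$. The result holds in every dimension, for all smooth nondegenerate fluxes and all analytic fluxes, and the range of $s$ is optimal. We also show that the kinetic defect measure has almost two derivatives in the velocity variable. The proof combines the dissipation in Kru\v{z}kov's contraction principle with a rearrangement of translates of the solution and a covering by anisotropic boxes.
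\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the regularizing effect of the scalar conservation law
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
u_t+\dv_x f(u)=0, & x\in\R^d,\ t>0,\\
u(0,x)=u_0(x), & x\in\R^d,
\end{array}\right.
\end{equation}
where $\|u_0\|_\infty\le M$. We write $a=f'$ for the characteristic speed, and solutions are understood in the sense of Kru\v{z}kov \cite{Kr}. The flux is assumed to satisfy one of the following conditions.
\begin{itemize}
\item[(H1)] $f$ is real analytic.
\item[(H2)] $f\in C^\infty$, and there are $M'>M$, $\alpha\in(0,1]$ and $C$ such that
\[
\big|\{|v|\le M':\ |\xi_0+a(v)\cdot\xi|<\delta\}\big|\le C\delta^\alpha
\quad\text{for all }\delta>0\text{ and }\xi_0^2+|\xi|^2=1 .
\]
\end{itemize}

If $d=1$ and $f$ is convex, Ole\u{\i}nik's inequality $\partial_xa(u)\le1/t$ shows that $\partial_xa(u)$ is a measure. Jabin \cite{Ja} conjectured that, for nondegenerate fluxes in any dimension,
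\begin{equation}\label{conj}
t\,\dv_x a(u(t,\cdot))\ \text{ is a locally bounded measure.}
\end{equation}
Here we determine the Sobolev regularity of $\dv_xa(u)$ and find the order predicted by \eqref{conj}. There are three obstacles when $d\ge2$.
\begin{itemize}
\item[(1)] The estimate cannot come from the regularity of $u$. For a smooth flux $\alpha\le1/d$, and $u$ has in general no more than $\alpha$ derivatives \cite{Ju,GJ1}. One has to find a cancellation among the $d$ terms of the divergence.
\item[(2)] There is no Lax--Ole\u{\i}nik formula. Backward characteristics may end on a shock, and $\dv_xa(u)$ is in general bounded on neither side.
\item[(3)] Averaging lemmas apply equally to solutions whose entropy production is a signed measure. For these the estimate is false, even for the one dimensional Burgers equation \cite{DW}.
\end{itemize}

We briefly recall what is known. In one dimension, the $BV$ regularity of $a(u)$ for nonconvex fluxes goes back to Cheng \cite{Ch}. Marconi \cite{Ma} proved it for all fluxes of polynomial degeneracy and showed that it can fail at a flat inflection point. In several dimensions, Hoff \cite{Ho} obtained $\dv_xa(u)\le1/t$ when $f''$ keeps a fixed direction; see \cite{Che} for other regularizing effects. A proof of \eqref{conj} was announced in \cite{GJ2}, but that preprint carries a note that the argument is incomplete. For general fluxes, Lions, Perthame and Tadmor \cite{LPT} proved fractional regularity of $u$, and Tadmor and Tao \cite{TT} raised the exponent to any $s<\alpha/(1+2\alpha)$. At best, this gives $\dv_xa(u)\in W^{-s,1}_{loc}$ for $s>1-\frac1{d+2}$. Even the optimal regularity of $u$ conjectured in \cite{LPT} (see \cite{CHJ} for a recent discussion) would give only $s>1-\frac1d$. We reach every $s>0$.

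The main work is done for the Burgers flux $a(v)=(v,\dots,v^d)$. We cover space-time by boxes adapted to the symmetries of this equation, on each of which $u$ has small oscillation. The $L^1$ distance between $u$ and a small translate of $u$ is small, so little of it can be dissipated. Consequently, in most boxes, $u$ is close to a solution which has no such dissipation in the thinnest direction of the box. The key observation is that the translates of such a solution can be rearranged into new entropy solutions, which are $BV$ in that direction and have the same average entropy production. This allows an induction on the number of directions in which the solution is not $BV$.

The results are stated in the next two subsections. Section \ref{pre} collects known facts. Section \ref{tech} introduces the boxes and the rearrangement, and section \ref{cov} constructs the covering. In section \ref{gen} we pass to general fluxes and prove the main theorems. Two auxiliary lemmas are proved in section \ref{app}.

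\subsection{Divergence of the characteristic speed}

Let $[\varphi]_\gamma$ be the $\gamma$-H\"older seminorm of $\varphi$ in $x$, with the supremum taken over all other variables. We write $W^{-s,1}=B^{-s}_{1,1}$.

\begin{theorem}\label{T1}
Let $d\ge1$, assume \textup{(H1)} or \textup{(H2)}, and let $\gamma\in(0,1)$. There is $C=C(f,M,\gamma)$ such that the entropy solution of \eqref{eq} satisfies
\begin{equation}\label{main}
\left|\frac1T\int_T^{2T}\!\!\int_{\R^d}a(u)\cdot\nabla_x\varphi\,dx\,dt\right|
\le \frac{C R^d}{T}\big(\|\varphi\|_\infty+T^\gamma[\varphi]_\gamma\big)
\end{equation}
for all $R\ge T>0$ and $\varphi\in C_c^\infty((T,2T)\times B_R)$. In particular,
\[
\dv_xa(u)\in L^1_{loc}\big((0,\infty);W^{-s,1}_{loc}(\R^d)\big)\quad\text{for every }s>0 .
\]
\end{theorem}

\subsection{Level sets and the kinetic measure}

Let $\chi(t,x,v)=\mathbf 1_{\{v<u(t,x)\}}$. By \cite{LPT}, $\chi_t+a(v)\cdot\nabla_x\chi=\partial_vm$ for a nonnegative measure $m$. Theorem \ref{T1} follows from the first estimate below, which says that the level set $\{u>v\}$ has almost one derivative in the direction $f''(v)$.

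\begin{theorem}\label{T2}
Under the assumptions of theorem \ref{T1}, let $K\subset(0,\infty)\times\R^d$ be compact. There is $C=C(f,M,\gamma,K)$ such that, for all $\zeta\in C_c^\infty$ supported in $K\times\R$,
\[
\left|\int\chi\,a'(v)\cdot\nabla_x\zeta\,dt\,dx\,dv\right|\le C\big(\|\zeta\|_\infty+[\zeta]_\gamma\big),
\qquad
\left|\int\partial_v^2\zeta\,dm\right|\le C\|\zeta\|_{C^\gamma_{t,x,v}} .
\]
\end{theorem}

\begin{remark}
The range $s>0$ is optimal, since $\dv_xa(u)$ has a singular part along a Lax shock. We do not prove \eqref{conj} in its literal form, which corresponds to \eqref{main} with $\gamma=0$ and without the average in time. Our proof also needs more smoothness of $f$ than the $C^2$ regularity with which \eqref{conj} is stated in \cite{GJ2}.
\end{remark}

\section{Preliminaries}\label{pre}

We write $X=(x_0,\dots,x_d)$ with $x_0=t$, and $e_0,\dots,e_d$ for the standard basis. The symbols $\nabla$ and $\dv$ refer to $X$. Put
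\[
F(v)=(v,f(v)),\qquad b=F'=(1,a),\qquad \cC_r=(-r,r)^{d+1}.
\]
Minimum and maximum are denoted by $\wedge$ and $\vee$. We let $\rho_\ell$ be an even nonnegative mollifier supported in the ball of radius $\ell$, in the variables indicated by the context. From now on, a \emph{solution} is an entropy solution of $\dv F(u)=0$ in a bounded open set $\Omega\subset\R^{d+1}$ with $|u|\le M$.

\begin{theorem}[\cite{Kr,LPT,Si}]\label{known}
Let $K\subset\Omega$ be compact. The constants below do not depend on the solutions.
\begin{enumerate}
\item[(i)] A bounded weak solution $u$ is an entropy solution if and only if $m_u(\cdot,v):=\dv F(u\wedge v)\ge0$ for all $v$. In that case $\chi_u=\mathbf 1_{\{v<u\}}$ satisfies $b(v)\cdot\nabla\chi_u=\partial_vm_u$, and the measure $\mu_u(E)=m_u(E\times\R)$ satisfies $\mu_u(K)\le C$.
\item[(ii)] If $u_1,\dots,u_n$ are solutions (constants are allowed), then
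\[
\dv F(u_1\wedge\dots\wedge u_n)\ge0\ge\dv F(u_1\vee\dots\vee u_n).
\]
\item[(iii)] Under \textup{(H2)} there is $\beta\in(0,1)$ such that $\|u(\cdot+z)-u\|_{L^1(K)}\le C|z|^\beta$ for small $z\in\R^{d+1}$. In particular the set of solutions is compact in $L^1_{loc}(\Omega)$.
\item[(iv)] Under \textup{(H2)}, after decreasing $\beta$, we have $\|(u-k)_\pm\|_{L^\infty(K)}\le C\|(u-k)_\pm\|_{L^1(\Omega)}^\beta$ for $|k|\le M$.
\end{enumerate}
\end{theorem}

Part (i) is the kinetic formulation of \cite{LPT}. Part (ii) follows from the doubling of variables, see \cite[Lemma 2.2]{Si}. Part (iii) is the averaging lemma of \cite{LPT}, in the local form of \cite[Section 5]{Si}, and (iv) is Silvestre's De Giorgi type estimate \cite[Theorem 6.1]{Si}. Note that over an open set on which $u$ takes values in a closed interval $I$, the measure $m_u$ is carried by $v\in I$.

\begin{definition}
The \textbf{$L^1$ dissipation} of two solutions is the nonnegative measure
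\[
\nu(u,\tilde u)=\dv F(u\wedge\tilde u)=-\dv F(u\vee\tilde u).
\]
\end{definition}

For $\zeta\in C_c^\infty(\Omega\times\R)$, the two quantities in theorem \ref{T2} are
\begin{equation}\label{AB}
\begin{split}
A_u(\zeta)&=\int\chi_u\,b'(v)\cdot\nabla\zeta\,dX\,dv,\\
B_u(\zeta)&=\int\partial_v^2\zeta\,dm_u=\int b(u)\cdot(\nabla\zeta)(X,u(X))\,dX-A_u(\zeta).
\end{split}
\end{equation}
The last equality comes from testing the kinetic equation with $\partial_v\zeta$ and integrating by parts in $v$.

The next lemma shows that $\nu(u,\tilde u)$ controls the entropy production of $u$ at the values taken by $\tilde u$.

\begin{lemma}\label{Lkr}
Let $u,\tilde u$ be solutions and $m_u^\ell(\cdot,v)=m_u(\cdot,v)*\rho_\ell$. Then $|\partial_vm^\ell_u|\le C/\ell$. Moreover, for every test function $\vartheta\ge0$ supported at distance more than $\ell$ from $\partial\Omega$,
\[
\int\vartheta(X)\,m_u^\ell(X,\tilde u(X))\,dX\le\int\rho_\ell(z)\,\big\langle\nu(u(\cdot-z),\tilde u),\vartheta\big\rangle\,dz .
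\]
\end{lemma}

\begin{proof}
Let $G=\chi_u*\rho_\ell$, the convolution being in $X$. Then $\partial_vm_u^\ell=b\cdot\nabla G$, which gives the first claim. Let $G_h$ be a mollification of $G$ in $v$, so that $\partial_vG_h\le0$. Test the kinetic equation of $\tilde u$ with $\vartheta G_h$. Levels far below $-M$ contribute nothing, and we get
\[
-\int\chi_{\tilde u}\,b\cdot\nabla(\vartheta G_h)\,dX\,dv=-\int\vartheta\,\partial_vG_h\,dm_{\tilde u}\ge0 .
\]
As $h\to0$ this becomes $\int\vartheta\chi_{\tilde u}\,\partial_vm_u^\ell\le-\int\chi_{\tilde u}\,G\,b\cdot\nabla\vartheta$. Carrying out the integration in $v$ on both sides proves the lemma.
\end{proof}

\section{Some technical lemmas}\label{tech}

In sections \ref{tech} and \ref{cov} we take $M=1$ and the Burgers flux
\[
b(v)=(1,v,\dots,v^d),
\]
which satisfies (H2). A \emph{dyadic} number is one of $1,\frac12,\frac14,\dots$. For $0\le j\le d$ we denote the variation in the last $d-j$ directions by
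\[
V_j(u;E)=\sum_{i=j+1}^d|\partial_iu|(E),\qquad\text{so that } V_d=0 .
\]

\subsection{Boxes}

We use the symmetries of the Burgers equation (compare \cite[Section 3]{Si}). Let $S_{c,\sigma}$ be the matrix defined by $b(c+\sigma v)=S_{c,\sigma}b(v)$ for all $v$. Then
\begin{equation}\label{S}
S_{c,\sigma}e_i=\sigma^i\Big(e_i+\sum_{k>i}\binom ki c^{k-i}e_k\Big),\qquad
S_{c,\sigma}S_{c',\sigma'}=S_{c+\sigma c',\sigma\sigma'} .
\end{equation}

\begin{definition}
A \textbf{box} $Q$ consists of a centre $X_Q$ and a \textbf{type} $(c,\sigma,\tau)$, where $\sigma,\tau$ are dyadic and $c\in\sigma\Z$. We set
\[
\Phi_Q(Y)=X_Q+\tau S_{c,\sigma}Y,\qquad Q_r=\Phi_Q(\cC_r),\qquad u_Q=\frac{u\circ\Phi_Q-c}{\sigma}.
\]
The \textbf{weight} and the \textbf{$\e$-cost} of $Q$ are
\[
w(Q)=\tau^d\sigma^{d(d+1)/2},\qquad |Q|_\e=(\sigma\tau)^\e w(Q).
\]
The box is \textbf{admissible} for $u$ if $Q_{20}\subset\Omega$ and $|u-c|\le\sigma$ a.e.\ in $Q_{20}$. An admissible box is \textbf{$\kappa$-active} if $\mu_u(Q_4)>\kappa\sigma^2w(Q)$. A family of boxes is \textbf{separated} if distinct boxes of the same type have disjoint sets $Q_1$.
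\end{definition}

The volume of $Q_r$ is $(2r)^{d+1}\tau w(Q)$. If $Q$ is admissible, then $|c|\le2$ and $u_Q$ is a solution in $\cC_{20}$. A change of variables and \eqref{S} give
\begin{gather}
\mu_u(Q_r)=\sigma^2w(Q)\,\mu_{u_Q}(\cC_r),\qquad
\nu(u,\tilde u)(Q_r)=\sigma w(Q)\,\nu(u_Q,\tilde u_Q)(\cC_r),\label{scale}\\
w(Q)\,V_j(u_Q;\cC_{20})\le C\,V_j(u;Q_{20}).\label{scaleV}
\end{gather}
If $P$ is an admissible box for $u_Q$ in $\cC_{20}$, then $\Phi_Q\circ\Phi_P$ defines an admissible box for $u$. The parameters $\sigma,\tau$, the weight and the cost are multiplicative under this composition.

Fix a smooth $\vartheta$ supported in $\cC_{13}$, with $0\le\vartheta\le1$ and $\vartheta=1$ on $\cC_{12}$. Then $\vartheta_Q=\vartheta\circ\Phi_Q^{-1}$ satisfies
\begin{equation}\label{cut}
|b(v)\cdot\nabla\vartheta_Q|+\sigma|b'(v)\cdot\nabla\vartheta_Q|\le C/\tau\qquad\text{for }|v-c|\le3\sigma .
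\end{equation}

\begin{lemma}\label{Lsep}
\textup{(i)} Every finite family of boxes has a separated subfamily such that, for each $Q$ in the family, $Q_1\subset Q'_3$ for some selected $Q'$ of the same type.

\textup{(ii)} In a separated family of admissible boxes with given $(\sigma,\tau)$, every point lies in at most $C(d)$ of the sets $Q_{20}$.
\end{lemma}

\begin{proof}
Boxes of one type are translates of each other. For (i), take a maximal disjoint subfamily in each type. For (ii), comparison of volumes bounds the overlap within one type. If the open sets $Q_{20}$ and $Q'_{20}$ meet, then $|c-c'|\le2\sigma$. Hence at most three types occur at each point.
\end{proof}

\begin{definition}
We say that \textbf{property $P(j,\e)$} holds if, for every $\Omega$ and every compact $K\subset\Omega$, there are $C$ and $\lambda_0>0$ such that the following is true. For every solution $u$ in $\Omega$ and every $\lambda\in(0,\lambda_0]$, there is a finite separated family of admissible boxes with
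\[
K\subset\bigcup Q_3,\qquad \lambda\le\sigma_Q\tau_Q\le C\lambda,\qquad
\sum w(Q)\le C\big(1+V_j(u;\Omega)\big)\lambda^{-\e}.
\]
\end{definition}

Cubes of type $(0,1,\tau)$ with $\lambda\le\tau<2\lambda$ show that $P(j,1)$ holds. We want $P(d,\e)$ for all $\e>0$, for the following reason.

\begin{lemma}\label{Lest}
Suppose that $K$ is covered by the sets $Q_3$ of finitely many admissible boxes, with $\sigma_Q\tau_Q\le\lambda\le1$ and total weight $W$. Then, for $\zeta\in C_c^\infty$ supported in $K\times\R$,
\[
|A_u(\zeta)|\le CW\big(\|\zeta\|_\infty+\lambda\|\nabla_x\zeta\|_\infty\big),\qquad
|B_u(\zeta)|\le CW\big(\|\zeta\|_\infty+\lambda^{1/2}\|\zeta\|_{C^2}\big).
\]
\end{lemma}

\begin{proof}
Number the boxes $Q^1,Q^2,\dots$ so that $\sigma_n$ is nonincreasing. Put
\[
I_n=[c_n-\sigma_n,c_n+\sigma_n],\qquad \vartheta_n=\vartheta_{Q^n},\qquad \psi_n=\vartheta_n\prod_{k<n}(1-\vartheta_k).
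\]
Then $\sum\psi_n=1$ on $K$, and $\nabla\psi_n=\sum_{k\le n}p_{nk}\nabla\vartheta_k$ with $\sum_n|p_{nk}|\le2$. The term $p_{nk}\nabla\vartheta_k$ vanishes outside $Q^n_{13}\cap Q^k_{13}$. If this set is nonempty and $k\le n$, then $I_n\subset[c_k-3\sigma_k,c_k+3\sigma_k]$. Thus \eqref{cut} gives
\begin{equation}\label{pu}
\sum_n\int\Big(|b(u)\cdot\nabla\psi_n|+\int_{I_n}|b'(v)\cdot\nabla\psi_n|\,dv\Big)dX\le C\sum_k\frac{|Q^k_{13}|}{\tau_k}\le CW .
\end{equation}
For $v\notin I_n$ the function $\chi_u(\cdot,v)$ is constant on $Q^n_{20}$, so only $v\in I_n$ contributes to $A_u(\psi_n\zeta)$. Therefore
\[
\sum_n|A_u(\psi_n\zeta)|\le CW\|\zeta\|_\infty+C\sum_n\sigma_n\tau_nw(Q^n)\|\nabla_x\zeta\|_\infty ,
\]
which gives the first estimate.

If $\sigma_n\le\lambda^{1/2}$, then $|B_u(\psi_n\zeta)|\le\mu_u(Q^n_{13})\|\zeta\|_{C^2}\le C\lambda\,w(Q^n)\|\zeta\|_{C^2}$ by \eqref{scale}. Otherwise $\tau_n\le\lambda^{1/2}$, and \eqref{AB} gives
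\[
|B_u(\psi_n\zeta)|\le|A_u(\psi_n\zeta)|+\|\zeta\|_\infty\int|b(u)\cdot\nabla\psi_n|\,dX+C\lambda^{1/2}w(Q^n)\|\nabla\zeta\|_\infty .
\]
Summing over $n$ and using \eqref{pu} proves the lemma.
\end{proof}

\subsection{Boxes with small entropy production}

It is essential that $\omega$ in the next lemma does not depend on $\sigma_*$. The first step of the proof is a H\"older estimate along chains of characteristics; for related estimates for continuous solutions see \cite{ACCM}.

\begin{lemma}\label{Lsmall}
There is a dyadic $\omega=\omega(d)\le\frac12$ with the following property. For every dyadic $\sigma_*$ there is $\kappa>0$ such that, if $u$ is a solution in $\cC_{20}$ with $\mu_u(\cC_4)\le\kappa$, then every point of $\overline{\cC_3}$ is the centre of an admissible box $P$ with $(\sigma_P,\tau_P)=(\sigma_*,\omega)$ and $P_{20}\subset\cC_4$.
\end{lemma}

\begin{proof}
\emph{Step 1: The case $\mu_u(\cC_4)=0$.} For a.e.\ $v$, the function $\chi_u(\cdot,v)$ is constant in the direction $b(v)$ in $\cC_4$. Let $|v|\le2$ and $0<\delta\le1/d$. The vectors $b(-i)$, $0\le i\le d$, form a basis, and $b(v-i\delta)=S_{v,\delta}b(-i)$. Hence there is $\omega_1=\omega_1(d)>0$ such that every $z\in S_{v,\delta}\cC_{\omega_1}$ can be written as
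\[
z=\sum_{i=0}^ds_i\,b(v-i\delta),\qquad\sum_{i=0}^d|s_i\,b(v-i\delta)|\le\tfrac18 .
\]
Follow these segments in order. Since $\chi_u$ is nonincreasing in $v$, for a.e.\ $v$ and each such $z$ we obtain
\begin{equation}\label{chain}
\chi_u(X+z,v-d\delta)\ge\chi_u(X,v)\qquad\text{for a.e. }X\in\cC_{15/4}.
\end{equation}
The set $S_{v,\delta}\cC_{\omega_1}$ contains a ball about $0$ of radius $\delta^d/C$, independent of $v$. So $u$ has a continuous representative in $\cC_{7/2}$. Now let $v\uparrow u(X)$ in \eqref{chain}, and argue in the same way with the levels $v+i\delta$. This gives
\[
|u(X+z)-u(X)|\le d\delta\qquad\text{for }X\in\overline{\cC_3},\ z\in S_{u(X),\delta}\cC_{\omega_1}.
\]
Take $\delta=\sigma_*/(4d)$, and let $c\in\sigma_*\Z$ be nearest to $u(X)$. By \eqref{S}, the norm of $S_{u(X),\delta}^{-1}S_{c,\sigma_*}$ is bounded in terms of $d$. Therefore, for a suitable $\omega(d)$, the box $P$ with centre $X$ and type $(c,\sigma_*,\omega)$ satisfies $P_{20}\subset\cC_{13/4}$ and $|u-c|\le\frac34\sigma_*$ on $P_{20}$.

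\emph{Step 2: Compactness.} Suppose that the lemma fails for a sequence $u^n$ with $\mu_{u^n}(\cC_4)\to0$. A subsequence converges in $L^1_{loc}$ to a solution $u$ with $\mu_u(\cC_4)=0$. Since $u$ is continuous in $\cC_{7/2}$, theorem \ref{known}(iv) on small balls shows that the convergence is uniform on $\cC_{13/4}$. Hence all the boxes of Step 1 are admissible for $u^n$ when $n$ is large. This contradiction proves the lemma.
\end{proof}

\subsection{Solutions with no $L^1$ dissipation in one direction}

For a given $j\ge1$ we write $u_s=u(\cdot+se_j)$, and we consider solutions in $\cC_{20}$ such that
\begin{equation}\label{nodiss}
\nu(u,u_s)=0\ \text{ in }\cC_{12}\qquad\text{for all }|s|\le2 .
\end{equation}
We show that the superlevel sets of an average of translates of $\chi_u$ are again entropy solutions. Kinetic densities with this property also underlie Brenier's $L^2$ formulation \cite{Br}.

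\begin{lemma}[Rearrangement]\label{Lre}
Assume \eqref{nodiss}. There are functions $U_\theta$, $0<\theta<1$, which are solutions in $\cC_{11}$ for a.e.\ $\theta$, such that
\[
\int_0^1m_{U_\theta}\,d\theta=\int_0^1m_{u_s}\,ds\ \text{ in }\cC_{11}\times\R,\qquad
\int_0^1V_{j-1}(U_\theta;\cC_{11})\,d\theta\le V_j(u;\cC_{20})+C .
\]
\end{lemma}

\begin{proof}
Call two solutions in $\cC_{11}$ \emph{compatible} if their $L^1$ dissipation vanishes there. Their minimum and maximum are then weak solutions, and hence entropy solutions by theorem \ref{known}(i) and (ii).

Let $u^1,u^2,u^3$ be pairwise compatible. The identity
\[
F(u^1\vee u^2\vee u^3)=\sum_iF(u^i)-\sum_{i<k}F(u^i\wedge u^k)+F(u^1\wedge u^2\wedge u^3)
\]
shows that $F(u^1\vee u^2\vee u^3)$ and $F(u^1\wedge u^2\wedge u^3)$ have the same divergence. By theorem \ref{known}(ii), it is zero. Thus $u^1\wedge u^2$ and $u^1\vee u^2$ are compatible with $u^3$. It follows that a pairwise compatible family remains so when we add to it the minimum or the maximum of two members.

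By \eqref{nodiss}, the functions $u_s$, $0\le s\le1$, are pairwise compatible. The pointwise $k$-th largest of $u_{s_1},\dots,u_{s_n}$ is obtained from them by taking minima and maxima, so it is a solution.

Let $G=\int_0^1\chi_{u_s}\,ds$, which is nonincreasing in $v$, and define $U_\theta$ by $\chi_{U_\theta}=\mathbf 1_{\{G>\theta\}}$ a.e. By the strong law of large numbers and Fubini's theorem, there is a sequence $s_i\in[0,1]$ such that $G_n=\frac1n\sum_{i\le n}\chi_{u_{s_i}}\to G$ for a.e.\ $(X,v)$. The function $\mathbf 1_{\{G_n>\theta\}}$ is the kinetic function of the $(\lfloor\theta n\rfloor+1)$-th largest of $u_{s_1},\dots,u_{s_n}$. For all but countably many $\theta$, the set $\{G=\theta\}$ is null. For these $\theta$, the function $U_\theta$ is an $L^1$ limit of solutions, and so it is a solution.

Since $\int_0^1\chi_{U_\theta}\,d\theta=G$ and $m$ depends linearly on $\chi$, the first identity follows. The coarea formula gives
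\[
\int_0^1|\partial_iU_\theta|(\cC_{11})\,d\theta=\int_{-1}^1|\partial_iG(\cdot,v)|(\cC_{11})\,dv .
\]
For $i>j$ this is at most $|\partial_iu|(\cC_{20})$. For $i=j$ it is at most $C$, because $\partial_jG=\chi_{u_1}-\chi_u$. This proves the lemma.
\end{proof}

\begin{lemma}\label{Lact}
Let $0\le j\le d$, and let $u$ be a solution in $\cC_{20}$ with $V_j(u;\cC_{20})\le1$. If $j\ge1$, assume \eqref{nodiss}, and assume that $P(j-1,\e)$ holds for all $\e>0$. Then for all $\kappa,\delta>0$ there is $C$ such that every separated family of $\kappa$-active boxes with given $(\sigma,\tau)$ and with $Q_{20}\subset\cC_4$ satisfies
\[
\sum w(Q)\le C(\sigma\tau)^{-\delta}.
\]
\end{lemma}

\begin{proof}
Let $j=0$. The measure $\mu_{u_Q}$ is the divergence of a Lipschitz function of $u_Q$, and the equation bounds $|\partial_0u_Q|$ by the spatial variation. Hence $\kappa<\mu_{u_Q}(\cC_4)\le CV_0(u_Q;\cC_{20})$. Now \eqref{scaleV} and lemma \ref{Lsep}(ii) give $\sum w(Q)\le C/\kappa$.

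Let $j\ge1$. Choose $p=\sigma^d\tau/C(d)\le\frac12$ so that each $Q_1-X_Q$ contains the ball $B_p$, and put $\ell=(\sigma p)^{1/\beta}$. Let $H(X,v)\ge0$ be the mollification of $\int_0^1m_{u_s}\,ds$ at scale $\ell$ in $X$ and at scale $\ell^2$ in $v$.

\emph{Step 1: $H$ is regular in $v$.} Let $|g|\le1$ be compactly supported in $\cC_6\times\R$, and let $\zeta$ be its mollification at the same scales. Then $\|\zeta\|_\infty\le1$ and $\|\zeta\|_{C^2}\le C\ell^{-4}$. By lemma \ref{Lre}, $\int g\,\partial_v^2H=\int_0^1B_{U_\theta}(\zeta)\,d\theta$. Apply $P(j-1,\e)$ to $U_\theta$, with $\Omega=\cC_{11}$, $K=\overline{\cC_7}$ and $\lambda$ a small fixed multiple of $\ell^8$. Lemmas \ref{Lest} and \ref{Lre} then give, for every $\e>0$,
\begin{equation}\label{H1}
\int_{\cC_6\times\R}|\partial_v^2H|\,dX\,dv\le C_\e\,\ell^{-8\e}.
\end{equation}

\emph{Step 2: $H$ is small at the values of $u$.} For $s\in[0,1]$ and $s'\in[-1,2]$ we have $\nu(u_s,u_{s'})=0$ in $\cC_{11}$. So for a fixed cutoff $\vartheta'\in C_c^\infty(\cC_7)$ equal to $1$ on $\cC_6$, and for $|z|\le\ell$,
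\[
\langle\nu(u_s(\cdot-z),u_{s'}),\vartheta'\rangle\le C\|u_s(\cdot-z)-u_s\|_{L^1(\cC_7)}\le C\ell^\beta .
\]
We apply lemma \ref{Lkr}. The mollification in $v$ changes $m^\ell_{u_s}$ by at most $C\ell$, and hence
\begin{equation}\label{H2}
\int_{-1}^2\int_{\cC_6}H\big(X,u(X+s'e_j)\big)\,dX\,ds'\le C\ell^\beta .
\end{equation}

\emph{Step 3: Conclusion.} For $c\in\sigma\Z$, let $E_c$ be the union of the sets $Q_4$ over the boxes of type $(c,\sigma,\tau)$ in the family. Put
\[
Z_c=E_c-[0,1]e_j+B_\ell\subset\cC_6,\qquad I_c=[c-2\sigma,c+2\sigma],\qquad I_c^*=[c-3\sigma,c+3\sigma].
\]
Over $E_c$ the measure $m_u$ is carried by $|v-c|\le\sigma$. Since the boxes are active and $\ell^2\le\sigma$,
\begin{equation}\label{H3}
\kappa\sigma^2\sum w(Q)\le C\sum_c\mu_u(E_c)\le C\sum_c\int_{Z_c}\int_{I_c}H\,dv\,dX .
\end{equation}

Let $h\ge0$ be a $C^2$ function on $\R$, and let $k$ be a minimum point of $h$ on $I_c$. From $h(k\pm\sigma)\ge0$ we get $\sigma|h'(k)|\le h(k)+\sigma\int_{I_c^*}|h''|$. Taylor's formula then yields
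\begin{equation}\label{H4}
\int_{I_c}h\le C\sigma\min_{I_c}h+C\sigma^2\int_{I_c^*}|h''| .
\end{equation}
If $X\in Z_c$, then, as $\ell\le p$, there are a box $Q$ of type $(c,\sigma,\tau)$ and an interval of $s'\in[-1,2]$ of length $2p$ on which $X+s'e_j\in Q_6$. On $Q_6$ we have $|u-c|\le\sigma$. Therefore, for a.e.\ $X\in\cC_6$,
\begin{equation}\label{H5}
2p\sum_c\mathbf 1_{Z_c}(X)\min_{I_c}H(X,\cdot)\le3\int_{-1}^2H\big(X,u(X+s'e_j)\big)\,ds' .
\end{equation}
Apply \eqref{H4} to $h=H(X,\cdot)$ in \eqref{H3}, and use \eqref{H1}, \eqref{H2} and \eqref{H5}. We find
\[
\kappa\sigma^2\sum w(Q)\le C\sigma p^{-1}\ell^\beta+C_\e\sigma^2\ell^{-8\e}\le C_\e\,\sigma^2(\sigma^{d+1}\tau)^{-8\e/\beta}.
\]
Taking $\e$ small proves the lemma.
\end{proof}

\subsection{Building block: a covering which halves the cost}

\begin{lemma}\label{Lstep}
Let $0\le j\le d$. If $j\ge1$, assume $P(j-1,\e)$ for all $\e>0$. For every $\e_0\in(0,1)$ there are $\eta>0$ and $N\in\mathbb N$ with the following property. Let $u$ be a solution in $\cC_{20}$ such that
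\begin{equation}\label{good}
V_j(u;\cC_{20})\le1\qquad\text{and, if }j\ge1,\qquad\int_{-2}^2\nu(u,u_s)(\cC_{12})\,ds\le\eta .
\end{equation}
Then $\overline{\cC_3}$ is covered by the sets $P_1$ of finitely many admissible boxes with
\[
\sigma_P\ge2^{-N},\qquad 2^{-N}\le\tau_P\le\tfrac12,\qquad\sum|P|_{\e_0}\le\tfrac12 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: The case of no dissipation.} Let $u$ be as in lemma \ref{Lact}. We claim that $\overline{\cC_3}$ is covered by the sets $Q_3$ of finitely many admissible boxes, with $Q_{20}\subset\cC_4$ and arbitrarily small total $\e_0$-cost.

Choose a dyadic $\sigma_*$ with $\sigma_*^{\e_0}\le\omega/2$, and take $\kappa$ from lemma \ref{Lsmall}. For a dyadic $\tau_1<\frac1{20}$, let $\mathcal H_0$ be a separated family of type $(0,1,\tau_1)$, with centres in $\overline{\cC_3}$, whose sets $Q_3$ cover $\overline{\cC_3}$. Given $\mathcal H_n$, apply lemma \ref{Lsmall} to $u_Q$ for every $Q\in\mathcal H_n$ which is not $\kappa$-active. This covers $\overline{Q_3}$ by finitely many sets $P_1$ with $P_{20}\subset Q_4$. Let $\mathcal H_{n+1}$ be extracted from all these boxes $P$ by lemma \ref{Lsep}(i).

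The boxes of $\mathcal H_n$ have $(\sigma,\tau)=(\sigma_*^n,\omega^n\tau_1)$. The active boxes of $\mathcal H_0,\dots,\mathcal H_{n-1}$, together with all of $\mathcal H_n$, give a covering of $\overline{\cC_3}$. By lemma \ref{Lact} with $\delta=\e_0/2$, the active boxes have total cost at most
\[
C\sum_{k\ge0}(\sigma_*^k\omega^k\tau_1)^{\e_0/2}\le C\tau_1^{\e_0/2},
\]
where $C$ does not depend on $\tau_1$. By lemma \ref{Lsep}(ii), the weight of $\mathcal H_n$ is at most $C/(\omega^n\tau_1)$, so its cost is at most $C2^{-n}/\tau_1$. The claim follows by taking first $\tau_1$ small and then $n$ large.

\emph{Step 2: Compactness.} Suppose that for every $n$ the lemma fails for a solution $u^n$, with $\eta=1/n$ and $N=n$. A subsequence converges in $L^1_{loc}$ to a solution $u$ with $V_j(u;\cC_{20})\le1$. If $j\ge1$, dominated convergence gives $\nu(u,u_s)=0$ in $\cC_{12}$ for a.e.\ $|s|\le2$. This distribution is continuous in $s$, so \eqref{nodiss} holds. Take a covering for $u$ as in Step 1.

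Let $Q$ be one of its boxes, of type $(c,\sigma,\tau)$. By theorem \ref{known}(iv), $|u^n-c|\le2\sigma$ on $Q_{10}$ for large $n$. If $\sigma\le\frac14$, put $\sigma'=4\sigma$ and choose $c'\in\sigma'\Z$ with $|c-c'|\le2\sigma$. Otherwise put $(c',\sigma')=(0,1)$. In both cases $|u^n-c'|\le\sigma'$ on $Q_{10}$, and the matrix $S_{c,\sigma}^{-1}S_{c',\sigma'}$ and its inverse are bounded in terms of $d$. So for some dyadic $\omega'(d)\le\frac12$, the set $Q_3$ is covered by at most $C(d)$ sets $P_1$ of type $(c',\sigma',\omega'\tau)$ with $P_{20}\subset Q_{10}$.

The resulting finite family does not depend on $n$, and it is admissible for $u^n$ when $n$ is large. Its cost is at most $C(d)$ times that of the covering from Step 1, so it can be made smaller than $\frac12$. This is a contradiction for large $n$.
\end{proof}

\section{Covering construction}\label{cov}

We first show that few boxes can violate the second condition in \eqref{good}.

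\begin{lemma}\label{Lbud}
Let $1\le j\le d$, and assume $P(j,\e_1)$ for some $\e_1\in(0,1]$. For every compact $K\subset\Omega$ there are $C$ and $\tau_0>0$ with the following property. Let $u$ be a solution in $\Omega$ and $V=V_j(u;\Omega)$. Consider a separated family of admissible boxes with given $(\sigma,\tau)$, where $\tau\le\tau_0$ and $Q_{20}\subset K$. Then, for $|s|\le2$,
\[
\sum w(Q)\,\nu\big(u_Q,u_Q(\cdot+se_j)\big)(\cC_{12})\le C(1+V)\sigma^{-\e_1}.
\]
\end{lemma}

\begin{proof}
Put $\ell=\sigma^j\tau$, $z=s\ell e_j$ and $Y_j=\operatorname{span}\{e_i:i>j\}$. Fix compact sets $K\subset K'\subset K''\subset\Omega$, each in the interior of the next. We take $\tau_0$ so small that translations of size $C\ell$ map each of these sets into the next.

\emph{Step 1.} We claim that
\begin{equation}\label{shift}
\|u(\cdot+z)-u\|_{L^1(K')}\le C(1+V)\sigma^{1-\e_1}.
\end{equation}
Let $\lambda_0$ be given by $P(j,\e_1)$ for $K'$. If $\sigma>\lambda_0$ the claim is trivial. Otherwise take the covering of $K'$ with $\lambda=\sigma$. Its boxes $P$ satisfy $\sigma_P^j\tau_P\ge(\sigma_P\tau_P)^j\ge\ell$. Hence, by \eqref{S}, the vector $z_P=s\ell\sigma_P^{-j}S_{c_P,\sigma_P}e_j$ satisfies
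\[
P_3+z_P\subset P_5,\qquad z-z_P\in Y_j,\qquad|z-z_P|\le C\ell .
\]
Let $\bar u$ be the mollification of $u$ at scale $\ell$ in the variables of $Y_j$, with $\bar u=u$ if $j=d$. By the Poincar\'e inequality in these variables, the function
\[
g(X)=|u-\bar u|(X)+\sup_{h\in Y_j,\ |h|\le C\ell}|\bar u(X+h)-\bar u(X)|
\]
satisfies $\|g\|_{L^1(K'')}\le C\ell V$. For a.e.\ $X\in P_3\cap K'$,
\[
|u(X+z)-u(X)|\le2\sigma_P+g(X+z)+g(X+z_P).
\]
At most $C\log(2/\sigma)$ pairs $(\sigma_P,\tau_P)$ occur, so by lemma \ref{Lsep}(ii) the sets $P_5$ overlap at most $C\log(2/\sigma)$ times. Integration gives
\[
\|u(\cdot+z)-u\|_{L^1(K')}\le C\sum_P\sigma_P\tau_Pw(P)+C\ell V\log(2/\sigma).
\]
Since $\ell\le\sigma$, this implies \eqref{shift}.

\emph{Step 2.} Let $Q$ be a box of the given family, of type $(c,\sigma,\tau)$. The translation of $u_Q$ by $se_j$ corresponds to the translation of $u$ by $z_c=s\tau S_{c,\sigma}e_j$. Here $z_c-z\in Y_j$ and $|z_c-z|\le C\ell$.

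Let $T_c$ be the truncation to $[c-\sigma,c+\sigma]$, and let $\tilde u=u(\cdot+z)$. On $Q_{20}$ we have
\[
F(u\wedge\tilde u)=F(u\wedge T_c\tilde u)+F(\tilde u\wedge(c-\sigma))-F(c-\sigma).
\]
By theorem \ref{known}(i), it follows that $\dv F(u\wedge T_c\tilde u)\le\nu(u,\tilde u)$ there. On $Q_{13}$ we also have $u(\cdot+z_c)=T_cu(\cdot+z_c)$. Testing with $\vartheta_Q$ and using \eqref{cut}, we get
\[
\nu\big(u,u(\cdot+z_c)\big)(Q_{12})\le\nu(u,\tilde u)(Q_{13})+\frac C\tau\int_{Q_{13}}|T_cu(X+z_c)-T_cu(X+z)|\,dX .
\]
We sum first over the boxes with a given $c$, and then over $c$. The coarea formula gives $\sum_cV_j(T_cu;\Omega)\le2V$. Hence, by \eqref{scale} and lemma \ref{Lsep}(ii),
\[
\sigma\sum w(Q)\,\nu\big(u_Q,u_Q(\cdot+se_j)\big)(\cC_{12})\le C\nu(u,\tilde u)(K)+C\sigma^jV .
\]
Finally, $\nu(u,\tilde u)=\dv[F(u\wedge\tilde u)-F(u)]$, so $\nu(u,\tilde u)(K)\le C\|\tilde u-u\|_{L^1(K')}$. Together with \eqref{shift}, this proves the lemma.
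\end{proof}

\begin{theorem}\label{Tcov}
Property $P(j,\e)$ holds for all $0\le j\le d$ and all $\e>0$.
\end{theorem}

\begin{proof}
We use induction on $j$, so lemma \ref{Lstep} is available. Fix $\e_0\in(0,1)$, take $\eta$ and $N$ from that lemma, and put $\delta=\e_0/(2N)$. We shall show that
\begin{equation}\label{boot}
P(j,\e_1)\ \Longrightarrow\ P(j,\e)\qquad\text{whenever }\e_0\le\e<\e_1\le\min\{1,\e+\delta\}.
\end{equation}
Since $P(j,1)$ holds, finitely many applications of \eqref{boot} give $P(j,\e_0)$.

\emph{Step 1: Construction.} Let $K\subset\Omega$ be compact, let $K_1\subset\Omega$ be a compact neighbourhood of $K$, and let $V=V_j(u;\Omega)$. Fix a small dyadic $\tau_0$, independent of $u$. Let $\mathcal G^{\tau_0}$ be a separated family of type $(0,1,\tau_0)$ with $K\subset\bigcup Q_3$ and $Q_{20}\subset K_1$.

Call an admissible box $Q$ \emph{good} if $u_Q$ satisfies \eqref{good}, and \emph{bad} otherwise. The \emph{children} of a good box are the images under $\Phi_Q$ of the boxes given by lemma \ref{Lstep}. Since $\e\ge\e_0$, their total $\e$-cost is at most $\frac12|Q|_\e$. The children of a bad box are the images of a fixed finite family of type $(0,1,\frac12)$, centred in $\overline{\cC_3}$, whose sets $P_1$ cover $\overline{\cC_3}$. Their total cost is at most $C_0|Q|_\e$, with $C_0=C_0(d)$. In both cases the children $P$ are admissible, $P_{20}\subset Q_{20}$, and the sets $P_1$ cover $Q_3$.

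For $\tau=\tau_0/2,\tau_0/4,\dots$ in turn, collect all children with parameter $\tau$ of the boxes in $\bigcup_{\tau'>\tau}\mathcal G^{\tau'}$. Let $\mathcal G^\tau$ be extracted from them by lemma \ref{Lsep}(i). Then $\mathcal G=\bigcup_\tau\mathcal G^\tau$ is separated. From parent to child, $\tau$ is at least halved and $\sigma$ is divided by at most $2^N$. Therefore
\begin{equation}\label{depth}
\sigma_Q\ge\tau_Q^N\qquad\text{for all }Q\in\mathcal G .
\end{equation}

\emph{Step 2: Total cost.} Fix $(\sigma,\tau)$. By \eqref{scaleV} and lemma \ref{Lsep}(ii), the boxes of $\mathcal G$ with these parameters which violate the first condition in \eqref{good} have total weight at most $CV$. By lemma \ref{Lbud} on $K_1$, those which violate the second have total weight at most $C\eta^{-1}(1+V)\sigma^{-\e_1}$. Using \eqref{depth} and summing over dyadic $\sigma$ and $\tau$, we obtain
\[
\sum_{Q\in\mathcal G\text{ bad}}|Q|_\e\le C(1+V)\sum_\tau\tau^{\e}\sum_{\sigma\ge\tau^N}\sigma^{-\delta}\le C(1+V)\sum_\tau\tau^{\e_0/2}\le C(1+V).
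\]
Let $\Sigma$ be the cost of the finitely many boxes of $\mathcal G$ with $\tau\ge\tau_{\min}$. Each of them either lies in $\mathcal G^{\tau_0}$ or is a child of another one. So
\[
\Sigma\le C+\tfrac12\Sigma+C_0C(1+V).
\]
Letting $\tau_{\min}\to0$ gives $\sum_{Q\in\mathcal G}|Q|_\e\le C(1+V)$.

\emph{Step 3: Conclusion.} Every point of $K$ lies in the sets $Q_3$ of an infinite sequence of boxes of $\mathcal G$. The sequence starts in $\mathcal G^{\tau_0}$, and each box has the type of a child of the preceding one. At each step, $\sigma\tau$ is thus divided by a factor between $2$ and $4^N$. Hence, for $\lambda\le\tau_0$, the boxes of $\mathcal G$ with $\lambda\le\sigma\tau\le4^N\lambda$ give a finite covering of $K$. By Step 2, their weight is at most $C(1+V)\lambda^{-\e}$. This proves \eqref{boot} and the theorem.
\end{proof}

\section{General fluxes}\label{gen}

We say that a flux has \textbf{property $(E)$} if, for every $\Omega$, every compact $K\subset\Omega$ and every $\e>0$, there is $C$ such that
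\begin{equation}\label{E}
|A_u(\zeta)|\le Cr^{-\e}\big(\|\zeta\|_\infty+r\|\nabla_x\zeta\|_\infty\big),\qquad
|B_u(\zeta)|\le Cr^{-\e}\big(\|\zeta\|_\infty+r\|\zeta\|_{C^2}\big)
\end{equation}
for all solutions $u$ in $\Omega$, all $r\in(0,1]$ and all $\zeta\in C_c^\infty$ supported in $K\times\R$. By \eqref{AB}, only small $r$ needs to be considered. The Burgers flux has property $(E)$ in every dimension: apply lemma \ref{Lest} to the covering given by $P(d,\e/2)$ with $\lambda=r^2$.

\begin{lemma}\label{Laff}
Suppose that the flux with speed $\tilde a:\R\to\R^k$ has property $(E)$. Let $a=a_0+L\tilde a$, where $a_0\in\R^d$ and $L:\R^k\to\R^d$ is linear. Then the flux with speed $a$ has property $(E)$, with constants that are uniform for bounded $a_0$ and $L$.
\end{lemma}

\begin{proof}
For $y\in\R^d$ put $U^y(t,\xi)=u(t,y+ta_0+L\xi)$. Test the entropy inequalities of $u$ with
\[
(t,x)\mapsto\int\phi(t,\xi)\,g(x-ta_0-L\xi)\,d\xi,\qquad\phi,g\ge0 .
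\]
The result is the integral against $g(y)\,dy$ of the entropy inequality for $U^y$, with speed $\tilde a$ and test function $\phi$. Using countably many entropies and functions $\phi$, we see that $U^y$ is an entropy solution on its domain for a.e.\ $y$.

Take $\phi_0\in C_c^\infty(\R^k)$ with integral $1$, and put $\zeta^y(t,\xi,v)=\phi_0(\xi)\,\zeta(t,y+ta_0+L\xi,v)$. Since $\int\nabla\phi_0=0$, formulas \eqref{AB} give
\[
A_u(\zeta)=\int A_{U^y}(\zeta^y)\,dy,\qquad B_u(\zeta)=\int B_{U^y}(\zeta^y)\,dy .
\]
By a partition of unity we may assume that the supports of $\phi_0$, and of $\zeta$ in $X$, are small. Then only $y$ in a bounded set contribute, and for these $y$ the function $U^y$ is defined on a fixed cube containing the support of $\zeta^y$ well in its interior. Applying \eqref{E} to $U^y$ proves the lemma.
\end{proof}

After replacing $u$ by $u/M$, it follows that polynomial fluxes have property $(E)$, uniformly for bounded degree and bounded coefficients. To pass to smooth fluxes we need two lemmas, whose proofs are in section \ref{app}.

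\begin{lemma}[Oscillation lemma]\label{Losc}
Assume \textup{(H2)}. There is $q\ge1$ such that, for all small $\sigma>0$, every solution in $\cC_1$ with $\mu_u(\cC_1)\le\sigma^q$ satisfies $\osc_{\cC_{\sigma^q}}u\le\sigma$.
\end{lemma}

\begin{lemma}[Stability lemma]\label{Lstab}
Assume \textup{(H2)}. There is $\Lambda\ge2$ with the following property. Let $u$ be a solution in $\cC_\Lambda$ with oscillation at most $\sigma\le1$, and let $\tilde f$ be the Taylor polynomial of $f$ of degree $k+2$ at $\operatorname{ess\,inf}u$. Then there is a solution $\tilde u$ for the flux $\tilde f$ in $\cC_2$, with values in $[\operatorname{ess\,inf}u,\operatorname{ess\,sup}u]$, such that
\[
\|u-\tilde u\|_{L^1(\cC_2)}\le C_k\,\sigma^{k\beta/2}.
\]
\end{lemma}

\subsection{Proof of theorem \ref{T2}}

\begin{proof}
\emph{Step 1: A decomposition under \textup{(H2)}.} Fix $\e>0$. Let $r$ be small, let $\sigma=r^\e$, and choose $k$ with $k\beta\e\ge2$. Call a dyadic cube $D\subset\R^{d+1}$ with centre $X_D$ and side $\varrho$ \emph{flat} if the oscillation of $u$ on $X_D+\varrho\,\cC_\Lambda$ is at most $\sigma$.

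At most $C\sigma^{-2q}\varrho^{-d}$ cubes of side $\varrho$ near $K$ fail to be flat. This is trivial if $\varrho\ge\sigma^q/C$. Otherwise, lemma \ref{Losc} shows that each such cube satisfies
\[
\mu_u\big(X_D+\Lambda\varrho\sigma^{-q}\cC_1\big)>\sigma^q(\Lambda\varrho\sigma^{-q})^d .
\]
These enlarged cubes lie in a fixed compact subset of $\Omega$ and overlap at most $C\sigma^{-q(d+1)}$ times, which gives the bound.

Cover $K$ by dyadic cubes of a fixed small side. Repeatedly subdivide every cube which is not flat and has side greater than $r$. We end with a finite family of cubes, each of which is flat or has side at most $r$, such that
\begin{equation}\label{whit}
\sum_D\varrho_D^d\le C\sigma^{-2q}\log(2/r).
\end{equation}
Order them by decreasing side. As in lemma \ref{Lest}, form a partition of unity $\psi_D$ from cutoffs which equal $1$ on $D$ and are supported in $X_D+\varrho_D\cC_1$. Only boundedly many earlier cutoffs of each size meet the support of $\psi_D$. Hence $|\nabla^i\psi_D|\le C\varrho_D^{-i}$ for $i=1,2$.

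\emph{Step 2: Property $(E)$.} We claim that $A_u(\psi_D\zeta)$ and $B_u(\psi_D\zeta)$ are bounded by $C\varrho_D^d$ times the right-hand sides of \eqref{E}. If $\varrho_D\le r$, this is immediate from \eqref{AB}.

If $D$ is flat, rescale $X_D+\varrho_D\cC_1$ to $\cC_1$, which produces the factor $\varrho_D^d$. Let $\zeta_D$ be the rescaled function $\psi_D\zeta$. Then
\[
\|\nabla_x\zeta_D\|_\infty\le C\big(\|\zeta\|_\infty+\|\nabla_x\zeta\|_\infty\big),\qquad\|\zeta_D\|_{C^2}\le C\|\zeta\|_{C^2}.
\]
Take $\tilde f$ and $\tilde u$ from lemma \ref{Lstab}. We have $\|u-\tilde u\|_{L^1(\cC_2)}\le Cr$, and $|f'-\tilde f'|+|f''-\tilde f''|\le Cr$ on the interval of values of $u$. So \eqref{AB} gives
\[
|A_u(\zeta_D)-A_{\tilde u}(\zeta_D)|\le Cr\|\nabla_x\zeta_D\|_\infty,\qquad
|B_u(\zeta_D)-B_{\tilde u}(\zeta_D)|\le Cr\|\zeta_D\|_{C^2},
\]
where $A_{\tilde u}$ and $B_{\tilde u}$ are formed with $\tilde f$. The claim now follows from property $(E)$ for polynomial fluxes.

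Summing over $D$ with \eqref{whit}, we obtain \eqref{E} with $(2q+2)\e$ in place of $\e$. Since $q$ does not depend on $\e$, every flux satisfying (H2) has property $(E)$.

Now let $f$ be analytic, with $a$ not constant. Write $a=a_0+L\tilde a$, where $\tilde a$ is analytic and the functions $1,\tilde a_1,\dots,\tilde a_k$ are linearly independent. On a compact interval, the derivatives of $(1,\tilde a)$ up to some fixed order span $\R^{k+1}$ at every point. This implies (H2) for $\tilde a$, see \cite[Section 2.3]{Si}. By lemma \ref{Laff}, property $(E)$ also holds under (H1).

\emph{Step 3: H\"older test functions.} Write $\zeta=\sum_{n\ge n_0}\zeta_n$, where $\zeta_{n_0}$ is the mollification of $\zeta$ in $x$ at a fixed small scale $2^{-n_0}$, and $\zeta_n$ is the difference of the mollifications at scales $2^{-n}$ and $2^{1-n}$. Then
\[
\|\zeta_n\|_\infty+2^{-n}\|\nabla_x\zeta_n\|_\infty\le C2^{-n\gamma}\big(\|\zeta\|_\infty+[\zeta]_\gamma\big).
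\]
Apply the first inequality of \eqref{E} with $r=2^{-n}$ and $\e=\gamma/2$, and sum over $n$. For $B_u$, mollify in all variables and use $r=4^{-n}$ and $\e=\gamma/4$. This proves the theorem.
\end{proof}

\subsection{Proof of theorem \ref{T1}}

\begin{proof}
In theorem \ref{T2}, take $\zeta(t,x,v)$ to be $\varphi(t,x)$ times a cutoff in $v$ equal to $1$ on $[-M,M]$. Then $A_u(\zeta)=\int a(u)\cdot\nabla_x\varphi$, which gives \eqref{main} for $T=R=1$. For general $R\ge T$, replace $u$ by $u(Tt,Tx)$, and use a partition of unity subordinate to $C(R/T)^d$ unit balls.

Finally, let $\psi\in C_c^\infty((0,\infty)\times\R^d)$, and let $\Delta_n$ be the Littlewood--Paley blocks in $x$. Testing with $\psi\,\Delta_ng$, where $|g|\le1$, gives
\[
\|\Delta_n(\psi\dv_xa(u))\|_{L^1_{t,x}}\le C2^{n\gamma}.
\]
Choose $\gamma<s$, multiply by $2^{-ns}$ and sum over $n\ge0$. This proves the theorem.
\end{proof}

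\section{Appendix}\label{app}

\begin{proof}[Proof of lemma \ref{Losc}]
Let $\delta=\sigma/4$, and let $\varrho$ be a large power of $\sigma$, to be chosen. Let $G$ be the mollification of $\chi_u$ at scale $\varrho$ in $X$ and at scale $\varrho^2$ in $v$. If $\mu_u(\cC_1)\le\varrho^{d+6}$, the kinetic equation gives
\[
|b(v)\cdot\nabla G|\le C\varrho^{-d-5}\mu_u(\cC_1)+C\varrho\le C\varrho\qquad\text{in }\cC_{1/2}\times[-M',M'].
\]
Let $[v-\delta,v]\subset[-M',M']$. By (H2) we can choose $d+1$ points $v_i$ of this interval, one after another, so that each $b(v_i)$ has distance at least $\delta^{1/\alpha}/C$ from the span of the preceding ones. Hence every $z$ with $|z|\le h:=\delta^{(d+1)/\alpha}/C$ can be written as $\sum s_ib(v_i)$ with $\sum|s_ib(v_i)|\le\frac14$. Follow these segments in decreasing order of $v_i$. Since $G$ is nonincreasing in $v$,
\[
G(X',v-\delta)\ge G(X,v)-C\varrho\qquad\text{for }X,X'\in B_{h/2}.
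\]
For the remaining values of $v$, either $G(X,v)=0$ or $G(X',v-\delta)=1$.

By theorem \ref{known}(iii), $\|G-\chi_u\|_{L^1(\cC_{1/2}\times\R)}\le C\varrho^\beta$. Also
\[
\int\big(\chi_u(X,v)-\chi_u(X',v-\delta)\big)_+\,dv=\big(u(X)-u(X')-\delta\big)_+ .
\]
It follows that the mean of $(|u(X)-u(X')|-\delta)_+$ over $X,X'\in B_{h/2}$ is at most $C\varrho^\beta h^{-d-1}$. So for some constant $k$, the mean of $(|u-k|-\delta)_+$ over $B_{h/2}$ obeys the same bound. Theorem \ref{known}(iv), rescaled, gives
\[
|u-k|\le\delta+C\big(\varrho^\beta h^{-d-1}\big)^\beta\qquad\text{in }B_{h/4}.
\]
If $\varrho$ is a sufficiently large power of $\sigma$, the right-hand side is at most $\sigma/2$. It remains to take $q$ so large that $\sigma^q\le\varrho^{d+6}$ and $\cC_{\sigma^q}\subset B_{h/4}$.
\end{proof}

\begin{proof}[Proof of lemma \ref{Lstab}]
Let $I=[\operatorname{ess\,inf}u,\operatorname{ess\,sup}u]$, so that $|f'-\tilde f'|\le C_k\sigma^k$ on $I$. Let $B\subset\R^d$ be a ball which contains the domain of dependence of $\cC_2$ at all times in $[-3,-2]$. Choose $\Lambda$ so that $\cC_\Lambda$ contains the $2$-neighbourhood of $[-3,2]\times B$.

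Put $h=\sigma^{k/2}$. By theorem \ref{known}(iii), there is a Lebesgue time $t_0\in(-3,-2)$ with $\|u(t_0)-u(t_0)*\rho_h\|_{L^1(B)}\le Ch^\beta$. Consider the datum equal to $u(t_0)*\rho_h$ in $B$ and to $\min I$ outside $B$. It has values in $I$ and total variation at most $C/h$. Let $\hat u$ and $\tilde u$ be the entropy solutions with this datum at time $t_0$, for the fluxes $f$ and $\tilde f$ respectively. Both take values in $I$.

The local $L^1$ contraction \cite{Kr} gives $\|u-\hat u\|_{L^1(\cC_2)}\le Ch^\beta$. The stability estimate with respect to the flux for $BV$ data (see \cite{BP}) gives
\[
\|\hat u(t)-\tilde u(t)\|_{L^1}\le C(t-t_0)\sup_I|f'-\tilde f'|\;TV(\hat u(t_0))\le C_k\,\sigma^k/h
\]
for $t_0\le t\le2$. Adding the two bounds proves the lemma.
\end{proof}

\end{document}
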